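\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\def\polylog{\operatorname{polylog}}
\def\len{\operatorname{len}}
\def\cost{\operatorname{cost}}
\def\Id{\mathrm{Id}}

\title{Bipartite Matching without Random Access:\\ Boolean Circuits of Near-Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle
\begin{abstract}
Given the adjacency matrix of a bipartite graph with $n$ vertices, we consider the problem of computing a maximum matching with a Boolean circuit or a multitape Turing machine. On a random access machine, $\tilde O(n^2)$ time\footnote{Throughout, $\tilde O$ hides factors polylogarithmic in $n$.} suffices (van den Brand et al., FOCS'20; Bernstein et al., 2025), but the generic simulation of these algorithms squares their running time. To our knowledge, the best earlier bound for circuits is $n^{\omega+o(1)}$, where $\omega$ is the matrix multiplication exponent, and it requires random bits. We present the following results:
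\begin{enumerate}
\item maximum bipartite matching has deterministic Boolean circuits of size $\tilde O(n^2)$,
\item it can be solved by a Las Vegas multitape Turing machine in expected time $\tilde O(n^2)$,
\item depth-first search in a digraph can be performed by a deterministic multitape Turing machine in time $\tilde O(n^2)$.
\end{enumerate}
The input has $\Theta(n^2)$ bits, so the first result determines the circuit complexity of bipartite perfect matching up to polylogarithmic factors. Our main tool is a table of edge lengths, independent of the input, under which every vertex labeling makes only $\tilde O(n)$ edges tight. It allows an augmenting path algorithm to fetch the edges it needs long before it needs them.
\end{abstract}
\newpage

\section{Introduction}\label{sec:Intro}
Bipartite matching has been a benchmark both for algorithm design and for circuit complexity. On a random access machine (RAM), the algorithm of Hopcroft and Karp~\cite{HK73} from 1973 takes $O(n^{5/2})$ time on graphs with $n$ vertices. For graphs with $m$ edges, van den Brand et al.~\cite{B+20} obtained $\tilde O(m+n^{3/2})$ and Chen et al.~\cite{C+22} obtained $m^{1+o(1)}$. Combinatorial algorithms running in $n^{2+o(1)}$ time were found by Chuzhoy and Khanna~\cite{CK24} and by Bernstein, Blikstad, Saranurak, and Tu~\cite{BBST24}. Bernstein, Blikstad, Li, Saranurak, and Tu~\cite{BBLST25} then gave a deterministic bound of $\tilde O(n^2)$. For a graph given by its adjacency matrix, the RAM complexity is thus near-linear in the input size.

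In circuit complexity, the perfect matching function is the standard example of the power of negations. Razborov~\cite{Raz85} proved that its monotone circuits have size $n^{\Omega(\log n)}$, and Cavalar et al.~\cite{CGRSS25} raised this to $2^{n^{\Omega(1)}}$. General circuits of polynomial size exist, but the degree of the polynomial does not follow from the algorithms above. A circuit has no random access: reading one cell at a computed address takes a number of gates linear in the size of the memory. The known general simulation turns RAM time $t$ into Turing machine time, and then circuit size, $\tilde O(t^2)$~\cite{CR73,PF79}. For matching this gives $\tilde O(n^4)$.

Better bounds come from algebraic and from parallel algorithms. The determinant test of Lov\'asz~\cite{Lov79} gives randomized circuits of size $n^{\omega+o(1)}$ for perfect matching. The smallest bound announced for $\omega$ is $9/4$, over the complex numbers~\cite{OAI26}. A parallel algorithm with $\tilde O(n^2)$ work and depth $D$ can be simulated with $D$ rounds of sorting, so the algorithm of van den Brand et al.~\cite{BGJV25} gives randomized circuits of size $\tilde O(n^{5/2})$. Removing the random bits with the argument of Adleman~\cite{Adl78} multiplies the size by the length of the input. As far as we know, it has been open whether matching has circuits of size $n^{2+o(1)}$, even randomized ones.

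More is known for the special case of directed reachability. Ashvinkumar et al.~\cite{ABPS26} give a parallel algorithm with near-linear work and depth $n^{0.136}$ on dense graphs. Cao et al.~\cite{CFRY19} give a randomized external memory algorithm whose cost is within polylogarithmic factors of sorting.

\subsection{Our results}
All graphs are given as adjacency matrices and all gates have fan-in at most two. Our main result is that, up to polylogarithmic factors, circuits match the RAM bound:
\begin{theorem}\label{Thm:Circuit}
For every $n$, there is a Boolean circuit of size $\tilde O(n^2)$ which, given any bipartite graph with $n$ vertices, outputs a maximum matching.
\end{theorem}
The circuit uses no random bits and is correct on every input. The perfect matching function with $n/2$ vertices on each side depends on all its $n^2/4$ variables, so it needs at least $n^2/4-1$ gates. Hence Theorem~\ref{Thm:Circuit} is optimal up to polylogarithmic factors, which we have not tried to optimize. By the standard vertex-splitting reduction, the same bound holds for the maximum number of vertex-disjoint paths between two vertex sets of a digraph. Evaluating the circuit also gives a data-oblivious matching algorithm, of the kind sought in secure computation~\cite{BSA13}, that needs no oblivious RAM.

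The circuit has a fixed table hardwired into it. We do not know how to construct this table deterministically, but a random one works for all inputs with high probability. This gives our second result:
\begin{theorem}\label{Thm:LasVegas}
There is a randomized multitape Turing machine which, given a bipartite graph with $n$ vertices, always outputs a maximum matching and has expected running time $\tilde O(n^2)$.
\end{theorem}

For graph search, a much simpler argument needs no table:
\begin{theorem}\label{Thm:DFS}
There is a deterministic multitape Turing machine which, given a digraph with $n$ vertices, computes its lexicographically first depth-first search forest and its strongly connected components in time $\tilde O(n^2)$.
\end{theorem}

\section{Overview of Techniques}\label{sec:HighLevel}
We work with Turing machines and convert to circuits at the end. A Turing machine can sort, so it can perform a large batch of memory accesses at polylogarithmic cost each, provided all addresses are known in advance. Our budget allows $\tilde O(n)$ rounds that each touch $\tilde O(n)$ data, but only polylogarithmically many passes over the whole matrix.

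\paragraph{Lengths from a vertex order:}
Suppose first that we look for many disjoint paths in an acyclic graph with a known topological order. Give an edge that advances $g$ positions a length of about $g$. Every path then has length $O(n)$, while the reciprocals of all edge lengths sum to $O(n\log n)$. Lengths of this kind were used for decremental shortest paths by Probst Gutenberg and Wulff-Nilsen~\cite{PW20}, and they underlie the weighted push-relabel algorithm of~\cite{BBST24}. That algorithm makes $\tilde O(n^2)$ small steps, each at an address determined by the previous step, so we cannot use it.

We use the classical primal-dual method instead. In each round we compute the set of vertices reachable from the sources along tight edges. We then either augment, or raise by one the label of every vertex outside this set. There are $\tilde O(n)$ rounds. The difficulty is that $\Theta(n^2)$ edges may be tight in each of them.

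\paragraph{One length table for all graphs:}
We choose the length of each pair of positions at distance $g$ at random between $g$ and $2g$. A fixed labeling then makes $O(n\log n)$ pairs tight, except with probability $n^{-\Omega(n)}$. There are only $n^{O(n)}$ labelings, so a single table works for all of them. Since we count tight pairs in the \emph{complete} graph, no union bound over the $2^{\Theta(n^2)}$ inputs is needed. This is why our circuits are deterministic. In contrast, the random weights of the isolation lemma~\cite{MVV87} are only guaranteed to work with good probability for each fixed graph.

\paragraph{Fetching edges ahead of time:}
The same table leaves only $\tilde O(kn)$ edges with slack below $k$, for every $k$. Slacks change by at most one per round, so no other edge can become tight within $k$ rounds. For each power of two $k$, we keep a list of these edges and rebuild it every $k$ rounds from the next larger list. Each list costs $\tilde O(n)$ per round in the amortized sense.

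\paragraph{Dealing with cycles:}
A general digraph has no topological order. Here we follow the framework of Bernstein et al.~\cite{BBLST25}, who build an order from a weak expander hierarchy, add a star on each expanding set, extract cuts from distance labels, and finally replace flow on stars by flow in the graph. Sections~\ref{sec:Layouts} and~\ref{sec:Build} are a version of their framework for vertex capacities. We give full proofs because every step must run without random access. In our version, the stars are removed only in the analysis. The machine just collects the $\tilde O(n)$ edges that ever carried flow and solves the problem exactly on this sparse subgraph.

Section~\ref{sec:Prelim} fixes the model and notation. Section~\ref{sec:Flow} presents the length table and the flow algorithm. Section~\ref{sec:Layouts} turns the labels of this algorithm into cuts, and Section~\ref{sec:Build} constructs the vertex order; one lemma of that section is proved in the appendix. We show Theorems~\ref{Thm:Circuit} and~\ref{Thm:LasVegas} in Section~\ref{sec:Matching} and Theorem~\ref{Thm:DFS} in Section~\ref{sec:DFS}. Section~\ref{sec:Concl} lists open problems.

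\section{Preliminaries}\label{sec:Prelim}
We let $n$ be the number of vertices of the input graph and assume that it exceeds a suitable constant. We write $\lg$ for the base $2$ logarithm and set $\lambda=\lceil\lg n\rceil$. The notation $\tilde O(\cdot)$ hides a factor $\lambda^{O(1)}$, also for subproblems of size less than $n$. Graphs have no loops or parallel edges.

A \emph{machine} is a Turing machine with a constant number of linear tapes. Our data are lists of records with $\lambda^{O(1)}$ bits each. A machine sorts $k$ records in $\tilde O(k)$ time by merge sort. It can therefore perform a \emph{lookup} in time near-linear in the total length of two lists: each record of the first list receives the data stored under its key in the second. Recursion is implemented with a stack on one tape. We use the theorem of Pippenger and Fischer~\cite{PF79} that the first $t$ steps of a deterministic machine, on inputs of a fixed length at most $t$, can be simulated by a circuit of size $O(t\log t)$.

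A \emph{network} is a directed multigraph; we speak of its \emph{nodes} and \emph{arcs}. Each arc $e$ has a positive integer length $\len(e)$ and a capacity, which is a positive integer or $\infty$. Some nodes are \emph{sources}, some others are \emph{sinks}, and each of these has a positive integer \emph{quota}. A \emph{flow} $f$ is a nonnegative function on the arcs for which the net outflow of each source and the net inflow of each sink lie between $0$ and its quota, and all other nodes have net outflow $0$. A source or sink is \emph{saturated} if its quota is met. The \emph{value} $|f|$ is the total net outflow of the sources, and $\cost(f)=\sum_e f(e)\len(e)$. The \emph{congestion} of $f$ is the largest ratio of flow to capacity on an arc, and $f$ is \emph{feasible} if this is at most $1$.

The \emph{residual arcs} of a feasible flow are the arcs below capacity and the reversals of the arcs with positive flow. A reversal has the length of the original arc. Given integer node labels $d$, the \emph{slack} of a residual arc $e=(x,y)$ is $d(x)+\len(e)-d(y)$, and $e$ is \emph{tight} if its slack is $0$.

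The following lemma is a form of time-forward processing~\cite{CGGTVV95}.
\begin{Lem}\label{Lem:Sweep}
Let a digraph with at most $k$ nodes and arcs be given as a list, together with a set of start nodes and node labels that strictly increase along every arc. In $\tilde O(k)$ time, a machine can find all nodes reachable from the start nodes, and a path from a start node to any one specified reachable node.
\end{Lem}
\begin{proof}
Sort the nodes by label and mark the start nodes. Split the nodes into a first and a second half; no arc goes from the second to the first. Recurse on the subgraph induced by the first half. With two lookups, mark every unmarked node of the second half that has an arc from a marked node of the first half, and record one such arc. Then recurse on the subgraph induced by the second half. By induction, exactly the reachable nodes end up marked. Each of the $O(\log k)$ levels of recursion takes $\tilde O(k)$ time. To obtain the path, reverse the recorded arcs, negate the labels, and run the procedure again from the specified node.
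\end{proof}

\section{Augmenting Paths without Random Access}\label{sec:Flow}
In this section, we present the flow algorithm on which the rest of the construction is based.

\subsection{The length table}
A \emph{length table} assigns to each pair of distinct $i,j\in\{0,\ldots,n-1\}$ an integer $c(i,j)$ with
\[
|i-j|\le c(i,j)\le 2|i-j|-1.
\]
It is \emph{spread} if for every $N\le n$ and all vectors $a,b\in\{0,\ldots,n^2\}^N$, at most $24N\lambda$ pairs of distinct $i,j<N$ satisfy $c(i,j)=b_j-a_i$.

\begin{Lem}\label{Lem:Table}
Choose each $c(i,j)$ independently and uniformly from $\{g,\ldots,g+2^{\lfloor\lg g\rfloor}-1\}$, where $g=|i-j|$. Then $c$ is a length table, and it is spread with probability at least $1-1/n$.
\end{Lem}
\begin{proof}
The first claim is immediate. Fix $N$, $a$, and $b$, and let $X$ be the number of pairs with $c(i,j)=b_j-a_i$. Each entry has more than $|i-j|/2$ possible values, so
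\[
E[X]\le\sum_{i\ne j}\frac 2{|i-j|}\le 4N(1+\ln N)\le 4N\lambda .
\]
Since $X$ is a sum of independent indicators, the Chernoff bound gives $\Pr(X\ge x)\le 2^{-x}$ for $x\ge 6E[X]$. Hence $\Pr(X\ge 24N\lambda)\le 2^{-24N\lambda}$. There are $(n^2+1)^{2N}\le 2^{5N\lambda}$ choices of $(a,b)$, and $\sum_{N=1}^n2^{-19N\lambda}\le 1/n$.
\end{proof}

From now until the end of Section~\ref{sec:Matching}, and in the appendix, the machine has a length table $c$ on a separate tape. The entries are sorted by $\max\{i,j\}$, so those with $i,j<N$ can be read in $\tilde O(N^2)$ time. Time bounds are stated for a spread table. Correctness will hold for every length table.

\subsection{The flow algorithm}
For $N\le n$, an \emph{$N$-network} has $\tilde O(N)$ nodes, including distinct nodes $x_0,\ldots,x_{N-1}$ and $y_0,\ldots,y_{N-1}$. No $x_i$ is a source, and the quotas sum to $\tilde O(N)$. There are two kinds of arcs:
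\begin{itemize}
\item \emph{matrix arcs} $(x_i,y_j)$ for some set of pairs $i\neq j$, of capacity $\infty$ and length $c(i,j)$, and
\item \emph{listed arcs}, whose lengths are at most $n$ and whose capacities sum to $\tilde O(N)$.
\end{itemize}
All flow leaving a node $x_i$ has entered it on listed arcs. Hence every feasible flow satisfies
\begin{equation}\label{eq:volume}
\sum_e f(e)=\tilde O(N).
\end{equation}

\begin{Lem}\label{Lem:Flow}
Given an $N$-network and a positive integer $h=\tilde O(N)$, a deterministic machine computes in $\tilde O(N^2)$ time a feasible integral flow $f$ and node labels $d$ in $\{0,\ldots,h\}$ such that
\begin{enumerate}
\item every residual arc has nonnegative slack,
\item unsaturated sources have label $0$ and unsaturated sinks have label $h$, and
\item $\cost(f)\le h|f|$.
\end{enumerate}
If $c$ is not spread, the same holds with time $\tilde O(N^3)$.
\end{Lem}
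\begin{proof}
Start with $f=0$ and $d=0$. In each round, let $S$ be the set of nodes reachable from unsaturated sources along tight arcs. If $S$ contains an unsaturated sink, \emph{augment} by one unit along a tight path to it from an unsaturated source. Otherwise, \emph{raise} by one the label of every node outside $S$. Stop after the $h$th raise.

We first show correctness. A raise decreases the slack only of residual arcs leaving $S$, and these are not tight. An augmentation creates only reversals of tight arcs as new residual arcs, and these have positive slack. This gives the first item. Sources and sinks stay saturated once they are saturated. So a source that is unsaturated at the end was never raised, and a sink that is unsaturated at the end was raised every time. This gives the second item. The length of a tight path is the difference of the labels of its ends, so an augmentation adds at most $h$ to the cost. This gives the third item.

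The number of rounds is at most $h$ plus the sum of the quotas. Let $2^J=\tilde O(N)$ be a power of two exceeding both this bound and $N$. We keep one list with all listed arcs and all matrix arcs of positive flow. It has length $\tilde O(N)$ by~\eqref{eq:volume}. Every residual arc not obtained from this list is a matrix arc. Matrix arcs are always residual, so their slacks are always defined and nonnegative.

To find the tight matrix arcs, we keep lists $\Lambda_0,\ldots,\Lambda_J$. The list $\Lambda_J$ holds all matrix arcs with their lengths and never changes. Number the rounds from $0$. Before round $r$, go through the indices $p<J$ for which $2^p$ divides $r$, in decreasing order, and rebuild $\Lambda_p$ as the set of arcs of $\Lambda_{p+1}$ whose current slack is less than $2^p$.

We claim that a newly rebuilt $\Lambda_p$ contains all matrix arcs of slack less than $2^p$. This is clear for $p=J-1$. For smaller $p$, the list $\Lambda_{p+1}$ was last rebuilt before round $r$ or before round $r-2^p$. A round changes a slack by at most one. So an arc whose slack is now less than $2^p$ had slack less than $2^{p+1}$ at that time, and it belongs to $\Lambda_{p+1}$ by induction. In particular, $\Lambda_0$ is the set of tight matrix arcs in every round.

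It remains to bound the time. A matrix arc $(x_i,y_j)$ has slack $\sigma$ exactly when $c(i,j)=(d(y_j)+\sigma)-d(x_i)$. Since $h+2^J\le n^2$ and $c$ is spread, each $\sigma<2^J$ is the slack of at most $24N\lambda$ matrix arcs. Thus $|\Lambda_p|\le 24\lambda 2^pN$ for $p<J$, and the same holds for $p=J$ because $2^J>N$.

The lists are stored as a stack on one tape with $\Lambda_0$ on top. The lists to be rebuilt are always the topmost ones, so they can be popped, and each new list is computed from the current top list by lookups of labels. Rebuilding $\Lambda_p$ therefore takes $\tilde O(2^pN)$ time. It happens at most $2^{J-p}$ times, so all rebuilds take $\tilde O(2^JN)=\tilde O(N^2)$ time. In each round there are $\tilde O(N)$ tight arcs, and labels strictly increase along them. By Lemma~\ref{Lem:Sweep}, the rest of a round takes $\tilde O(N)$ time. The total is $\tilde O(N^2)$.

For an arbitrary length table, every list has at most $N^2$ arcs, and each round takes $\tilde O(N^2)$ time.
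\end{proof}

\section{Flows and Cuts in Layouts}\label{sec:Layouts}
Lemma~\ref{Lem:Flow} only excludes short augmenting paths. We now describe a structure under which its labels yield a small vertex cut. Let $L=2\lambda$, and let $\kappa\ge 4$ be an integer of size $\lambda^{O(1)}$ that is fixed in Section~\ref{sec:Build}.

Let $G$ be a digraph with $N\le n$ vertices. Given a linear order of the vertices, let $\tau(v)\in\{0,\ldots,N-1\}$ be the position of $v$. An edge $(u,v)$ is a \emph{forward edge} if $\tau(u)<\tau(v)$ and a \emph{back edge} otherwise. A \emph{star} is a pair $(T,I)$ where $I$ is an interval of the order and $\emptyset\ne T\subseteq I$. A \emph{layout} of $G$ consists of a linear order, a set $F$ of \emph{open} vertices, and a collection of stars, each with a \emph{level} in $\{1,\ldots,L\}$, such that
\begin{enumerate}
\item stars of the same level have disjoint intervals, and
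\item for every back edge $(u,v)$, either $v\in F$ or some star $(T,I)$ has $v\in T$ and $u\in I$.
\end{enumerate}
The \emph{restriction} of a layout to a vertex set $C$ has the induced order, the open set $F\cap C$, and the stars $(T\cap C,I\cap C)$ with $T\cap C\neq\emptyset$. It is a layout of the induced subgraph $G[C]$.

The \emph{network of a layout} has two nodes $v^-$ and $v^+$ for each vertex $v$ and one node, called a \emph{hub}, for each star. Its arcs are:
\begin{itemize}
\item for each vertex $v$, a \emph{vertex arc} $(v^-,v^+)$ of capacity $\kappa$ and length $1$,
\item for each edge $(u,v)$, an \emph{edge arc} $(u^+,v^-)$ of capacity $\infty$ and length $c(\tau(u),\tau(v))$, and
\item for each star $(T,I)$ with hub $z$ and each $v\in T$, \emph{star arcs} $(v^-,z)$ and $(z,v^-)$ of capacity $1$ and length $|I|$.
\end{itemize}
For disjoint vertex sets $A$ and $B$ and a positive integer $q\le\kappa$, an \emph{$(A,B,q)$-flow} is a flow in this network with sources $a^-$ for $a\in A$, sinks $b^-$ for $b\in B$, and all quotas equal to $q$. This is an $N$-network whose matrix arcs are the edge arcs. We call $v\in A\cup B$ saturated if $v^-$ is.

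A \emph{separation} of $G$ is a partition $(X,Z,Y)$ of the vertices, with empty parts allowed, such that no edge goes from $X$ to $Y$.

\begin{Lem}\label{Lem:FlowCut}
Given $G$, a layout of $G$, and $A$, $B$, $q$ as above, a deterministic machine computes in $\tilde O(N^2)$ time a feasible integral $(A,B,q)$-flow $f$ and a separation $(X,Z,Y)$ with
\[
|Z|\le\frac{96|f|+|F|}{\kappa},
\]
such that all unsaturated vertices of $A$ lie in $X\cup Z$ and all unsaturated vertices of $B$ lie in $Y\cup Z$.
\end{Lem}
\begin{proof}
Apply Lemma~\ref{Lem:Flow} with $h=16\kappa LN$ to get $f$ and $d$. Define $\pi(v^-)=2\tau(v)$ and $\pi(v^+)=2\tau(v)+1$, and for the hub $z$ of $(T,I)$ define $\pi(z)=2\min_{v\in I}\tau(v)$. Let $\phi=d-\pi$, so that $-2N<\phi\le h$. The \emph{rise} of an arc $(x,y)$ is $\phi(y)-\phi(x)$. Since slacks are nonnegative, we have:
\begin{enumerate}
\item[(a)] A residual arc $e$ has rise at most $4\len(e)$, because $\pi$ differs by at most $3\len(e)$ between its ends.
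\item[(b)] A vertex arc below capacity has rise at most $0$. So does the arc of a forward edge that advances $g$ positions, because its length is at most $2g-1$ and $\pi$ increases by $2g-1$ along it.
\item[(c)] The arc of a back edge that goes back $g$ positions has rise at most $(2g-1)+(2g+1)=4g$.
\end{enumerate}

Let $\rho(e)$ be the maximum of $0$ and the rise of $e$. By flow conservation, the sum of the rises weighted by $f$ is at most $(h+2N)|f|\le 2h|f|$. An arc $e$ with positive flow has rise at least $-4\len(e)$, by (a) applied to its reversal. Therefore
\begin{equation}\label{eq:rise}
\sum_e f(e)\rho(e)\le 2h|f|+4\cost(f)\le 6h|f|.
\end{equation}

For each integer \emph{threshold} $\theta$ with $0\le\theta<h/2$, let
\[
Z_\theta=\{v:\phi(v^-)\le\theta<\phi(v^+)\}\;\cup\;\{v:\phi(u^+)\le\theta<\phi(v^-)\text{ for some edge }(u,v)\}.
\]
Let $X_\theta$ consist of the vertices $v\notin Z_\theta$ with $\phi(v^-)\le\theta$, and let $Y_\theta$ consist of the remaining vertices outside $Z_\theta$. Every $u\in X_\theta$ has $\phi(u^+)\le\theta$, so an edge from $u$ to some $v\in Y_\theta$ would put $v$ in $Z_\theta$. Hence $(X_\theta,Z_\theta,Y_\theta)$ is a separation. Unsaturated sources have $\phi\le 0$ and unsaturated sinks have $\phi>h-2N\ge h/2$, so their vertices lie on the required sides.

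It remains to find a threshold with $Z_\theta$ small. Call $\theta$ \emph{good} if there is no star $(T,I)$ whose hub $z$ satisfies $\phi(z)-2\kappa|I|\le\theta<\phi(z)+2\kappa|I|$. The intervals of all stars have total size at most $LN$. So at most $4\kappa LN=h/4$ thresholds are excluded, and at least $h/4$ are good. We count the pairs $(v,\theta)$ where $\theta$ is good and $v\in Z_\theta$.

Suppose first that $\phi(v^-)\le\theta<\phi(v^+)$. By (b), the vertex arc $e$ of $v$ has $f(e)=\kappa$. For a given $v$, the number of such thresholds is at most $\rho(e)=f(e)\rho(e)/\kappa$.

Otherwise $\phi(u^+)\le\theta<\phi(v^-)$ for an edge $(u,v)$, which by (b) is a back edge. If $v\in F$, then (c) gives $\phi(v^-)-4N\le\theta<\phi(v^-)$. This accounts for at most $4N|F|$ pairs.

If $v\notin F$, some star $(T,I)$ with hub $z$ has $v\in T$ and $u\in I$. Then (c) gives $\phi(v^-)-4|I|\le\theta<\phi(v^-)$. As $\theta$ is good and $\kappa\ge4$, this forces $|\phi(v^-)-\phi(z)|>\kappa|I|$. So one of the two star arcs $e$ between $v^-$ and $z$ has $\rho(e)>\kappa|I|\ge4\len(e)$. By (a), this arc is not residual, which means $f(e)=1$. For this vertex and this star, the number of thresholds is at most $4|I|\le 4f(e)\rho(e)/\kappa$.

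No arc is charged twice. By~\eqref{eq:rise}, the number of pairs is at most $4N|F|+24h|f|/\kappa$. Dividing by $h/4$ shows that some threshold has $|Z_\theta|\le(96|f|+|F|)/\kappa$.

The machine computes, for every $v$, the minimum of $\phi(u^+)$ over the edges $(u,v)$. This takes $\tilde O(N^2)$ time. It can then evaluate $|Z_\theta|$ in $\tilde O(N)$ time for each of the $\tilde O(N)$ thresholds and pick the best.
\end{proof}

\section{Building a Layout without Open Vertices}\label{sec:Build}
When no vertex is open, the cut of Lemma~\ref{Lem:FlowCut} shows that the flow is large. However, the flow may use stars, which are not part of the graph. The next theorem removes all open vertices while ensuring that the stars can be simulated by a sparse subgraph.

\begin{theorem}\label{Thm:Layout}
Given a digraph $G$ with $n$ vertices, a deterministic machine computes in $\tilde O(n^2)$ time a layout of $G$ without open vertices and a set $H$ of $\tilde O(n)$ edges with the following property. For every feasible $(A,B,q)$-flow $f$, there is an $(A,B,q)$-flow of value $|f|$ and congestion at most $3$ which uses no star arcs, and uses the arc of an edge only if this edge is in $H$ or its arc is used by $f$.
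\end{theorem}

We fix the parameters
\[
R=9600\lambda^2(\lambda+1)^2,\qquad \beta=\frac1{100R},\qquad s=4RL,\qquad \kappa=\frac{800s\lambda}{\beta}.
\]
A \emph{unit demand} on a vertex set $T$ is a nonnegative matrix $b$ indexed by $T\times T$ whose row and column sums are at most $1$. To \emph{route} it means to send $b[u,v]$ units from $u^-$ to $v^-$ for all pairs simultaneously, where the loads of different pairs on an arc add up. The construction uses the following lemma, which is proved in Appendix~\ref{sec:Game} with a deterministic cut-matching game.

\begin{Lem}\label{Lem:Game}
Given a digraph with $N\le n$ vertices and a layout with open set $F$ of size $k\ge1$, a deterministic machine computes in $\tilde O(N^2)$ time one of the following:
\begin{enumerate}
\item a separation $(X,Z,Y)$ with $|Z|\le\beta k/(8\lambda)$ and $|X\cap F|,|Y\cap F|\le(1-\beta)k$, or
\item a set $T\subseteq F$ with $|T|\ge k/2$ and a set $H_T$ of $\tilde O(N)$ edges such that every unit demand on $T$ can be routed in the network of the layout with congestion at most $1/L$, using only vertex arcs, star arcs, and arcs of edges in $H_T$.
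\end{enumerate}
\end{Lem}

\subsection{The construction}
We start with an arbitrary order in which all vertices are open, no stars, and $H=\emptyset$. For $i=1,\ldots,L$, \emph{iteration} $i$ turns a layout with open set $F$, whose stars have levels less than $i$, into a new layout.

The iteration calls the following procedure on the whole vertex set. \texttt{Split}$(C)$ outputs a sequence of \emph{blocks} that partition $C$; each block is a \emph{piece} or a \emph{separator}.
\begin{itemize}
\item If $C\cap F=\emptyset$, output $C$ as a piece. Otherwise apply Lemma~\ref{Lem:Game} to $G[C]$ with the restriction to $C$ of the layout from the start of the iteration.
\item If the result is $(X,Z,Y)$, output $Z$ as a separator, then call \texttt{Split}$(Y)$, and then call \texttt{Split}$(X)$.
\item If the result is $(T,H_T)$, output $C$ as a piece, \emph{create} the star $(T,C)$ of level $i$, and add $H_T$ to $H$.
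\end{itemize}
The new order lists the blocks in the order of output, keeping the old order inside each block. The new stars are the created stars, together with the stars of the restrictions of the old layout to the pieces; the latter keep their levels. The new open set $F'$ consists of all vertices of separators and all vertices of $F$ that are not in the set $T$ of a star created in this iteration.

\subsection{Correctness}
\paragraph{The result is a layout:}
Each piece is an interval of the new order and keeps its old order. So its intersection with an old interval is an interval, and the intervals of each level are disjoint.

Now let $(u,v)$ be a back edge of the new order with $v\notin F'$. Then $v$ lies in a piece $C$. Suppose that $u\notin C$, and consider the separation $(X,Z,Y)$ that put $u$ and $v$ in different parts. Since $v\notin Z$ and $u$ comes after $v$, we have $u\in X$ and $v\in Y$. This contradicts the definition of a separation. So $u\in C$, and $(u,v)$ is also a back edge of the old order. If $v\in F$, then $v$ is in the set $T$ of the created star $(T,C)$. Otherwise some old star $(T,I)$ has $v\in T$ and $u\in I$, and the same holds for $(T\cap C,I\cap C)$.

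\paragraph{No vertex stays open:}
A set at depth $j$ of the recursion contains at most $(1-\beta)^jn$ vertices of $F$, which is less than $1$ for $j\ge\lambda/\beta$. Hence Lemma~\ref{Lem:Game} is applied on at most $\lambda/\beta$ depths. The sets at one depth are disjoint, so the separators contain at most
\[
\frac\lambda\beta\cdot\frac{\beta|F|}{8\lambda}=\frac{|F|}8
\]
vertices in total. In each piece, at most half of the vertices of $F$ stay open. Thus $|F'|\le\frac58|F|$. Since $(5/8)^{2\lambda}n<1$, no vertex is open after iteration $L$.

\paragraph{Removing the stars:}
Let $f$ be a feasible $(A,B,q)$-flow for the final layout. Lengths play no role in this part. For $i=0,\ldots,L$, let $\mathcal N_i$ be the network with all vertex arcs, the arcs of the edges in the final set $H$, the edge arcs used by $f$, and a hub with its star arcs for every star created in iterations $1,\ldots,i$. Each such star is taken with the set $T$ it had when it was created.

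Every star of a later layout arises by restrictions from exactly one created star. The stars of one layout that arise from the same created star have disjoint sets $T$. So if we identify each hub with the hub of its created star, distinct arcs remain distinct. In this way $f$ becomes a feasible flow in $\mathcal N_L$. Likewise, for a star $(T,C)$ created in iteration $i$, the routings given by Lemma~\ref{Lem:Game} become routings in $\mathcal N_{i-1}$ of congestion at most $1/L$. The vertex arcs and star arcs that they use all belong to vertices of $C$. Hence the routings for different stars created in iteration $i$ share no arc of finite capacity.

Consider a flow of congestion at most $\gamma$ in $\mathcal N_i$, where $i\ge1$. At the hub of each star $(T,C)$ created in iteration $i$, pair the incoming flow with the outgoing flow. Star arcs have capacity $1$, so this gives $\gamma$ times a unit demand on $T$. Replace the flow through the hub by $\gamma$ times a routing of this demand. No net outflow changes, and we obtain a flow in $\mathcal N_{i-1}$ of congestion at most $\gamma(1+1/L)$. Starting from $f$ and repeating this for $i=L,\ldots,1$ gives a flow in $\mathcal N_0$ of congestion at most $(1+1/L)^L<3$, as required.

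\subsection{Running time}
We process the recursion one depth at a time. For each depth, we tag the vertices, edges, and star memberships with the set $C$ that contains them, and sort by these tags. The input of each call is then contiguous and can be copied to the work tapes. This takes $\tilde O(n^2)$ time. The calls at one depth take $\sum_C\tilde O(|C|^2)=\tilde O(n^2)$ time and add $\sum_C\tilde O(|C|)=\tilde O(n)$ edges to $H$. Each vertex records its sequence of at most $\lambda/\beta$ choices among $Z$, $Y$, and $X$, and the new order is obtained by a stable sort on these sequences. There are $L$ iterations with $O(\lambda/\beta)$ depths each. This completes the proof of Theorem~\ref{Thm:Layout}.

\section{Maximum Bipartite Matching}\label{sec:Matching}
We now show Theorems~\ref{Thm:Circuit} and~\ref{Thm:LasVegas}. The algorithm starts with the empty matching and runs $300\lambda$ phases.

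\subsection{A single phase}
Let $M$ be the current matching. Let $G$ be the digraph obtained by directing the edges of $M$ from right to left and all other edges from left to right. Let $A$ and $B$ be the sets of unmatched vertices on the left and on the right, respectively. A phase has four steps.
\begin{enumerate}
\item Apply Theorem~\ref{Thm:Layout} to $G$, giving a layout and a set $H$.
\item Apply Lemma~\ref{Lem:FlowCut} to get an $(A,B,\kappa)$-flow $f$ and a separation $(X,Z,Y)$. Let $H'$ consist of $H$ and the edges whose arcs are used by $f$. By~\eqref{eq:volume}, $|H'|=\tilde O(n)$.
\item Form the network $\mathcal U$ with an arc $(v^-,v^+)$ for every vertex $v$ and an arc $(u^+,v^-)$ for every $(u,v)\in H'$. All arcs are listed arcs of capacity $1$ and length $1$. The sources and sinks are as in step 2, but with quota $1$. Apply Lemma~\ref{Lem:Flow} to $\mathcal U$ with $h=2n$, giving a flow $f'$.
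\item Replace $M$ by its symmetric difference with the set of edges whose arcs carry flow in $f'$.
\end{enumerate}

\subsection{Correctness}
In $G$, vertices of $A$ have no incoming edges and vertices of $B$ have no outgoing edges. For a matched vertex, its matching edge is either its only incoming edge or its only outgoing edge. So in step 4, a matched vertex either is untouched or exchanges its matching edge for exactly one other edge. An unmatched vertex gains one edge if it is saturated by $f'$ and none otherwise. The result is a matching of size $|M|+|f'|$.

Let $\Delta$ be the size of a maximum matching minus $|M|$. The symmetric difference of $M$ and a maximum matching contains $\Delta$ vertex-disjoint augmenting paths, and these are paths from $A$ to $B$ in $G$. Each of them meets $Z$ or has an end saturated by $f$, since otherwise it would lead from $X$ to $Y$ while avoiding $Z$. At most $2|f|/\kappa$ vertices are saturated by $f$. As there are no open vertices, $|Z|\le96|f|/\kappa$. Hence $\Delta\le98|f|/\kappa$.

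Take the flow that Theorem~\ref{Thm:Layout} provides for $f$ and divide it by $3\kappa$. It now puts at most one unit on each vertex arc, hence also on each edge arc, and it respects quotas of $1$. So it is a feasible flow in $\mathcal U$ of value $|f|/(3\kappa)$. The flow $f'$ is a maximum flow in $\mathcal U$. Indeed, a simple residual path has length less than $2n$, while by Lemma~\ref{Lem:Flow} a residual path from an unsaturated source to an unsaturated sink has length at least $2n$. Therefore
\[
|f'|\ge\frac{|f|}{3\kappa}\ge\frac{\Delta}{300}.
\]
Each phase thus multiplies $\Delta$ by at most $1-1/300$. After $300\lambda$ phases we have $\Delta\le ne^{-\lambda}<1$, so the matching is maximum.

\subsection{Running time}
We have described a deterministic machine that takes a bipartite graph and a length table and always outputs a maximum matching. If the table is spread, each phase takes $\tilde O(n^2)$ time on every graph, by Theorem~\ref{Thm:Layout} and Lemmas~\ref{Lem:Flow} and~\ref{Lem:FlowCut}.

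By Lemma~\ref{Lem:Table}, a spread table exists. Convert the machine into a circuit with the theorem of Pippenger and Fischer, using this $\tilde O(n^2)$ time bound, and replace the input bits that encode the table by constants. This shows Theorem~\ref{Thm:Circuit}.

For Theorem~\ref{Thm:LasVegas}, the machine first draws a table as in Lemma~\ref{Lem:Table}, which takes $\tilde O(n^2)$ time. The assumption that the table is spread was used only for the time bound of Lemma~\ref{Lem:Flow}. Without it, the running time grows by a factor of at most $\tilde O(n)$, and this case has probability at most $1/n$. The expected time is therefore $\tilde O(n^2)$.

\section{Depth-First Search}\label{sec:DFS}
In this section, we show Theorem~\ref{Thm:DFS}. We again keep lists of geometrically increasing sizes, but we select edges by their rank at the tail instead of by slack. Subgraphs that keep $2^p$ edges per vertex are familiar from the hierarchical sparsification of Henzinger, King, and Warnow~\cite{HKW99}.

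Let $2^J$ be the smallest power of two exceeding $n$, and let $\Lambda_J$ be the list of all edges. At the start, and each time the search visits a new vertex, let $r$ be the number of visited vertices. For the indices $p<J$ for which $2^p$ divides $r$, in decreasing order, we rebuild $\Lambda_p$ so that it holds, for every vertex $u$, the edges to the $2^p$ smallest unvisited out-neighbors of $u$, or to all of them if there are fewer.

These edges can all be found in $\Lambda_{p+1}$. To see this, note that at most $2^p$ vertices have been visited since $\Lambda_{p+1}$ was built. Either $\Lambda_{p+1}$ contained all unvisited out-neighbors of $u$ at that time, or it contained the $2^{p+1}$ smallest, of which at least $2^p$ are still unvisited.

As in Lemma~\ref{Lem:Flow}, the lists are stored as a stack. A rebuild of $\Lambda_p$ takes $\tilde O(2^pn)$ time and happens at most $2^{J-p}$ times, so all rebuilds take $\tilde O(n^2)$ time. Each of the $O(n)$ steps of the search visits the smallest unvisited out-neighbor of the current vertex, retreats if there is none, or starts a new tree. Such a step takes $\tilde O(n)$ time by scanning $\Lambda_0$ and the list of vertices.

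Finally, the strongly connected components are the trees of a second search on the reversed graph, with the vertices renumbered by decreasing finishing time~\cite{Sha81}. Reversal and renumbering are done by lookups and sorting. This shows Theorem~\ref{Thm:DFS}.

\section{Concluding Remarks}\label{sec:Concl}
We showed that maximum bipartite matching has Boolean circuits of size $\tilde O(n^2)$, which is optimal up to polylogarithmic factors for adjacency matrices. The only non-uniform ingredient is the length table. Can a spread table, or one with a polylogarithmically weaker guarantee, be constructed deterministically in $\tilde O(n^2)$ time? This would derandomize Theorem~\ref{Thm:LasVegas}.

Our flow algorithm spends one round per unit of flow, so it does not directly handle large capacities. We also leave open weighted matching and matching in non-bipartite graphs. Finally, our bounds do not improve for sparse graphs given as edge lists. Are there deterministic circuits of size $m^{1+o(1)}$ in that setting, even for directed reachability?

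\appendix

\section{Proof of Lemma~\ref{Lem:Game}}\label{sec:Game}
We use the cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV09}, with flows in both directions as in~\cite{Lou10} and with fake edges for unrouted demand as in~\cite{CGLNPS20}. Since we can afford time quadratic in $k$, we maintain all pairwise distances between the vectors of the game. The usual random projection can then be replaced by ball growing~\cite{LR99}.

\subsection{The game}
Let $\eta=1/(600\lambda)$ and $a=\lceil\eta k\rceil$. We keep two matrices $P$ and $Q$ indexed by $F\times F$, both initially the identity $\Id$. The matrix $P$ stays doubly stochastic, and $0\le Q\le P$ holds entrywise. Let $p_u$ denote row $u$ of $P$. We also keep a set $U\subseteq F$ and a radius $r$ such that the vectors $p_u$ with $u\in U$ lie in some Euclidean ball of radius $r$. Initially, $U=F$ and $r=1$.

The game has $2\lambda$ \emph{stages}. Each stage alternates between the following two steps until the first step ends it. Let $\delta=r/(2\lambda+2)$.

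\paragraph{Choosing two sets:}
Start with $A=K=\emptyset$. While $|K|<2\eta k$, let $w$ be the first vertex of $U\setminus K$, and define
\[
O_j=\{u\in U\setminus K:\|p_u-p_w\|\le j\delta\}\qquad\text{for }j=0,\ldots,\lambda+1.
\]
Since $|O_0|\ge1$ and $|O_{\lambda+1}|\le n$, some $j\le\lambda$ has $|O_{j+1}|\le2|O_j|$. Add $O_j$ to $A$ and $O_{j+1}$ to $K$.

When the loop ends, let $B=U\setminus K$. We have $|A|\ge|K|/2\ge\eta k$. By the triangle inequality, $\|p_u-p_v\|>\delta$ for all $u\in A$ and $v\in B$.

If $|B|\ge\eta k$, shrink $A$ and $B$ to exactly $a$ vertices each and go to the next step. Otherwise, the last set $O_{j+1}$ added to $K$ misses fewer than $3\eta k$ vertices of $U$, and its vectors lie within distance $(\lambda+1)\delta=r/2$ of the last vector $p_w$. Replace $U$ by this set, halve $r$, and end the stage.

Over all stages, $U$ loses fewer than $6\lambda\eta k=k/100$ vertices. In particular, the vertex $w$ above always exists.

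\paragraph{Mixing:}
Use Lemma~\ref{Lem:FlowCut} to compute an $(A,B,s)$-flow and a $(B,A,s)$-flow. If one of them has value less than $s(a-\beta k)$, stop and output its separation.

Otherwise, decompose both flows into unit walks from sources to sinks, discarding closed walks. For $u\in A\cup B$, let $\Pi'[u,v]$ be the number of walks from $u^-$ to $v^-$ divided by $s$. The other rows of $\Pi'$ are those of $\Id$. In each of the two flows, pair the unused units of source quota arbitrarily with the unused units of sink quota. Let $\Pi$ be obtained from $\Pi'$ by adding $1/s$ to the entry of each such pair. Then $\Pi$ is doubly stochastic, and the entries of $\Pi-\Pi'$ sum to at most $2\beta k$. With $W=(\Id+\Pi)/2$ and $W'=(\Id+\Pi')/2$, update
\[
P\leftarrow WP,\qquad Q\leftarrow W'Q .
\]
The new rows indexed by $U$ are convex combinations of the old ones, so they stay in the same ball.

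\paragraph{The output:}
If all stages are completed, let $Q_U$ be the $U\times U$ submatrix of $Q$. Output the set $T$ of vertices of $U$ whose row sum and column sum in $Q_U$ are both at least $0.8$. Let $H_T$ be the set of edges whose arcs were used by any of the flows.

\subsection{Correctness}
\paragraph{The first outcome:}
Suppose that we stop with a flow $f$ and a separation $(X,Z,Y)$. More than $\beta k$ sources and more than $\beta k$ sinks are unsaturated, and all their vertices are in $F$. The former are not in $Y$ and the latter are not in $X$. Hence $|X\cap F|,|Y\cap F|\le(1-\beta)k$. Since $|f|\le sk$, Lemma~\ref{Lem:FlowCut} gives $|Z|\le100sk/\kappa=\beta k/(8\lambda)$.

\paragraph{The number of mixing steps:}
Fix a stage, let $o$ be the center of its ball, and let $\Psi=\sum_{u\in U}\|p_u-o\|^2$. At the start of the stage, $\Psi\le kr^2$. A mixing step replaces $p_u$ by $\sum_v\Pi[u,v](p_u+p_v)/2$, and the $U\times U$ submatrix of $\Pi$ is doubly stochastic. By convexity and the parallelogram law, the new value of $\Psi$ is at most
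\[
\sum_{u,v\in U}\Pi[u,v]\left(\tfrac12\|p_u-o\|^2+\tfrac12\|p_v-o\|^2-\tfrac14\|p_u-p_v\|^2\right)\le\Psi-\frac{2a\delta^2}4\le\Psi-\frac{\eta kr^2}{8(\lambda+1)^2}.
\]
So a stage completes at most $8(\lambda+1)^2/\eta$ mixing steps, and the whole game completes at most $16\lambda(\lambda+1)^2/\eta=R$. By~\eqref{eq:volume}, $|H_T|=\tilde O(N)$.

\paragraph{The size of $T$:}
A mixing step turns $P-Q$ into $W(P-Q)+(W-W')Q$. The columns of $W$ sum to $1$ and the rows of $Q$ sum to at most $1$, so the sum of the entries of $P-Q$ grows by at most $\beta k$. At the end, this sum is at most $R\beta k=k/100$. The rows of $P$ outside $U$ have total weight at most $k/100$, and so do the columns outside $U$. Hence the entries of $Q_U$ sum to at least $0.97k$.

The matrix $Q_U$ has at most $k$ rows, each of sum at most $1$. So at most $0.03k/0.2=0.15k$ rows have sum below $0.8$. The same holds for columns, and therefore $|T|\ge0.99k-0.3k\ge k/2$.

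\paragraph{Routing a unit demand:}
At the end, $r=2^{-2\lambda}\le1/(100k)$. So two rows of $P$ indexed by $U$ differ by at most $0.02/k$ in each coordinate. Each column of $P$ sums to $1$, so it has an entry of at most $1/(0.99k)$ in a row indexed by $U$. It follows that all entries of $Q_U$ are at most $1.04/k$. For $u,v\in T$ and $x\in U$, let $\mu(u,x,v)=\min\{Q[u,x],Q[x,v]\}$. The minimum of two numbers is their sum minus their maximum, so
\begin{equation}\label{eq:overlap}
\sum_{x\in U}\mu(u,x,v)\ge0.8+0.8-1.04>\tfrac12 .
\end{equation}

Next we show that $Q$, viewed as a demand on $F$, can be routed with congestion at most $R/s$. The matrix $Q$ is a product of at most $R$ factors $W'$. Expanding the product writes $Q[u,x]$ as the total weight of sequences of moves from $u$ to $x$, with one move per factor. All factors have row and column sums at most $1$. So, summed over all pairs $(u,x)$, the sequences that move from $v$ to $w\ne v$ in a given factor have weight at most $W'[v,w]=\Pi'[v,w]/2$. Distribute this weight evenly over the $s\Pi'[v,w]$ walks from $v^-$ to $w^-$ found in that mixing step. Each walk receives at most $1/(2s)$. The walks of one step come from two feasible flows, so each step adds at most $1/s$ to the congestion.

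Now let $b$ be a unit demand on $T$. Split $b[u,v]$ among the vertices $x\in U$ in proportion to $\mu(u,x,v)$, and send each part from $u^-$ to $x^-$ and then on to $v^-$. By~\eqref{eq:overlap}, the part through $x$ is at most $2b[u,v]\mu(u,x,v)$. Summing over $v$, the first legs send at most $2Q[u,x]$ from $u^-$ to $x^-$. Summing over $u$, the second legs send at most $2Q[x,v]$ from $x^-$ to $v^-$. So $b$ can be routed with congestion at most $4R/s=1/L$, using only arcs that carried flow in the game.

\subsection{Running time}
There are $O(R)$ steps and hence $O(R)$ calls to Lemma~\ref{Lem:FlowCut}, which take $\tilde O(N^2)$ time in total.

To decompose a flow, replace each arc $e$ by $f(e)$ unit copies; there are $\tilde O(N)$ of them by~\eqref{eq:volume}. At each node, pair incoming with outgoing copies as far as possible, which is done by sorting. This links the copies into closed walks and walks from sources to sinks. The ends of the latter are found by $O(\log n)$ rounds of pointer doubling, each of which is one lookup.

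The machine stores $Q$ and the Gram matrix $\Gamma=PP^{\mathsf T}$ exactly. Their entries lie in $[0,1]$ and are multiples of $(2s)^{-2R}$, so they have $\lambda^{O(1)}$ bits. A mixing step replaces $Q$ by $W'Q$ and $\Gamma$ by $W\Gamma W^{\mathsf T}$. Since $W$ and $W'$ have at most $s+1$ nonzero entries per row, these products are computed by lookups on $O(sk^2)$ records.

To choose the two sets, the machine tabulates $\|p_u-p_w\|^2=\Gamma[u,u]+\Gamma[w,w]-2\Gamma[u,w]$. The centers $w$ are taken in increasing order, so one pass over this table supplies all rows that are needed, and each center takes $\tilde O(k)$ further time. Apart from the flows and their decomposition, each step therefore takes $\tilde O(k^2)$ time. This completes the proof of Lemma~\ref{Lem:Game}.

\end{document}
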